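\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\minor}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bp}{\mathbf{p}}

\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem*{Corollary}{Corollary}

\begin{document}

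\title{Goldbach numbers in intervals of length $N^{\eps}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11P32; Secondary 11N05, 11P55}
\keywords{Goldbach-type theorems, short intervals, Dirichlet polynomials}

\begin{abstract}
Put $r_G(n)=\sum_{m_1+m_2=n}\Lambda(m_1)\Lambda(m_2)$, let $\Sing(n)$ be
the singular series of Goldbach's problem, and fix $\eps>0$.
We prove unconditionally that
\[
  r_G(n)\sim\Sing(n)\,n
\]
for almost all even $n$ in every interval $[N,N+N^{\eps}]$.
In particular, the gaps between sums of two primes are $O(N^{\eps})$.
The Hardy--Littlewood formula for prime pairs up to $N$ likewise holds
for almost all even differences up to $N^{\eps}$.
\end{abstract}
\maketitle

\section{Introduction}

Languasco and Zaccagnini \cite{LZ2} expressed the Ces\`aro mean of order
$k>1$ of
\[
  r_G(n)=\sum_{m_1+m_2=n}\Lambda(m_1)\Lambda(m_2)
\]
in terms of the zeros of $\zeta(s)$, and Br\"udern, Kaczorowski and
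Perelli \cite{BKP} reached every $k>0$.
Such averages stand in for the conjecture of Hardy and Littlewood that
$r_G(n)\sim\Sing(n)n$ for even $n$, where
\[
  \Sing(n)=2\prod_{p>2}\Bigl(1-\frac1{(p-1)^2}\Bigr)
  \prod_{p\mid n,\ p>2}\frac{p-1}{p-2},
\]
so one would like to make them as short as possible.
Under the Riemann Hypothesis (RH), the formula for $k=0$ in \cite{LZ1}
gives the mean of $r_G(n)$ over $[N,N+H]$ once $H/\log^3N\to\infty$.
Unconditional results have required $H$ to exceed a specific power of
$N$. Our main result is that any power will do.

\begin{Theorem}\label{main}
Let $\eps,\eta,A>0$ and $N^{\eps}\le H\le N$. Then
\[
  |r_G(n)-\Sing(n)n|\le\eta\,\Sing(n)n
\]
for all but $O_{\eps,\eta,A}(H(\log N)^{-A})$ even $n\in[N,N+H]$, and
\[
  \Bigl|\sum_{m\le N}\Lambda(m)\Lambda(m+n)-\Sing(n)N\Bigr|
  \le\eta\,\Sing(n)N
\]
for all but $O_{\eps,\eta,A}(H(\log N)^{-A})$ even $n\in[1,H]$.
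\end{Theorem}

\begin{Corollary}
Fix $\eps>0$ and let $N\to\infty$.
The interval $[N,N+N^{\eps}]$ contains a sum of two primes, and
\[
  \sum_{N<n\le N+H}r_G(n)\sim HN+\tfrac12H^2
  \qquad(N^{\eps}\le H\le N).
\]
If $N$ is odd, then $N=p_1+p_2+p_3$ with $p_3\le N^{\eps}$.
\end{Corollary}

For the average, use $r_G(n)\ll n\log^2n$ and
$\sum_{n\le x,\,2\mid n}\Sing(n)=x+O(\log x)$; odd $n$ are negligible.
For the last assertion, note that the numbers $N-p_3$ are too many to be
all exceptional.

Intervals this short were previously accessible only conditionally.
Following Linnik \cite{Linnik}, K\'atai and Montgomery--Vaughan
\cite{MV} showed that RH gives gaps $O(\log^2N)$ between Goldbach
numbers. Kaczorowski, Perelli and Pintz \cite{KPP} treated almost all
$n$ in intervals of polylogarithmic length under the generalized RH.

The unconditional results known to us are as follows.
The two asymptotic formulae were obtained for $H\ge N^{1/3+\eps}$ by
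Mikawa \cite{Mikawa} and Perelli--Pintz \cite{PP}, and for
$H\ge N^{8/33+\eps}$ by Matom\"aki, Radziwi\l\l\ and Tao \cite{MRT}.
If one asks only that almost all even $n$ be Goldbach numbers, the
exponent was lowered to $7/108$ by Jia, to $11/180$ by Harman and to
$7/120$ by Grimmelt; see \cite{Grimmelt}.
For a single Goldbach number, the exponent $21/800$ that follows from
work of Baker--Harman--Pintz and Jia was lowered to $21/860$ by R.~Li
\cite{RLi}.
The recent bound $N^{1/2}(\log N)^{100}$ for the full exceptional set
\cite{LiLiu}, which rests on a zero-free half-plane, gives no information
on intervals shorter than $N^{1/2}$.
We use only the classical zero-free regions.
Our relative error is $o(1)$, whereas \cite{MRT} saves any power of
$\log N$ in its range, and our constants are ineffective.

The proof rests on the following mean value theorem.

\begin{Theorem}\label{mean}
For every $0<\eps<1/20$ there is $\delta>0$ with the following property.
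Let $X=DL$ with $2\le L\le X^{1/3-\eps}$, and let
\[
  A(t)=\sum_{D<d\le2D}\frac{a(d)}{d^{1+it}},\qquad
  B(t)=\sum_{L<p\le2L}\frac{b(p)}{p^{1+it}},
\]
where $|a(d)|,|b(p)|\le1$ and $p$ runs over primes.
For every measurable $\cS\subset[-X^{1-\eps},X^{1-\eps}]$,
\[
  \int_{\cS}|A(t)B(t)|^2\dx t\ll_{\eps}
  X^{-\delta}+\log X\,\sup_{t\in\cS}|B(t)|^2 .
\]
\end{Theorem}

The classical mean value theorem gives this for $L\le X^{\eps}$, and
large value estimates extend the range to $L\le X^{C\eps}$.
Here the range of $L$ does not shrink with $\eps$.

If Theorem~\ref{mean} failed, the fractions $d/p$ lying in a short
interval would carry information about their numerators $d$.
In \S\ref{sec:multiples}--\ref{sec:colouring} we turn this information
into a colouring of the numerators with a power of $X$ colours.
In \S\ref{sec:lists}--\ref{sec:none} we show that no such colouring
exists.

Several ingredients have precedents.
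The reduction to short arcs follows \cite{PP} and \cite{MRT}, and
Ramar\'e's identity is used as by Matom\"aki and Radziwi\l\l\ \cite{MR}.
The weights $\one_{r\mid d}-1/r$ of \S\ref{sec:multiples} come from Tao
\cite{Tao}, and Helfgott and Radziwi\l\l\ \cite{HR} studied them by the
trace method on a different graph.
The passage from many eigenvectors to small non-expanding sets in
\S\ref{sec:colouring} is an idea of Arora, Barak and Steurer \cite{ABS};
compare Bourgain and Gamburd \cite{BG}.
The pigeonhole argument in \S\ref{sec:lists} is a counting form of the
conditioning lemma of Raghavendra and Tan \cite{RT}.

\section{Settings}\label{sec:settings}

Write $\cL=\log N$, $e(\alpha)=e^{2\pi i\alpha}$ and
$\widehat F(\alpha)=\sum_xF(x)e(x\alpha)$.
We may assume that $\eps,\eta<1/20$ and that $N$ is large.
By subdivision, it suffices to take $H=N^{\eps}$ and to let $n$ run over
the even integers in an interval $I$ of length $H$.
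Here $I\subset[N,2N]$ in the first problem and $I\subset[1,N]$ in the
second. Put, respectively,
\[
  [F,G]_n=\sum_{m<n}F(n-m)G(m)
  \qquad\text{or}\qquad
  [F,G]_n=\sum_{m\le N}F(n+m)G(m).
\]
Let $\rho(x,w)$ be the indicator of the integers with no prime factor
$\le w$, and set
\[
  z_0=\exp(\cL^{3/4}),\quad z=N^{1/3-\eta},\quad Y=N^{1/2-\eta},\quad
  \Lambda^\sharp(m)=\rho(m,z_0)\prod_{p\le z_0}\Bigl(1-\frac1p\Bigr)^{-1}.
\]
Let $G=\Lambda-\Lambda^\sharp$, restricted to $[1,2N]$ or $[1,N]$
respectively. Fix a smooth $V$ with $0\le V\le1$, supported in
$[\eta/2,3]$ and equal to $1$ on $[\eta,2]$.
We approximate the indicator of the primes by
\[
  F(x)=V(x/N)\rho(x,z)g(x),\qquad
  g(x)=1-\#\{p\mid x: z<p\le Y\}.
\]
Then
\begin{equation}\label{split}
  [\Lambda,\Lambda]_n
  =[\Lambda,\Lambda^\sharp]_n+[\Lambda-\cL F,G]_n+\cL\,[F,G]_n .
\end{equation}

By the fundamental lemma of the sieve and the Bombieri--Vinogradov
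theorem \cite[Lemma 6.3, Theorem 17.1]{IK}, the first term is $n$, or
$N$, times
\[
  (1+o(1))\prod_{p\le z_0}\Bigl(1-\frac1p\Bigr)^{-1}
  \prod_{p\le z_0,\ p\nmid n}\Bigl(1-\frac1{p-1}\Bigr)
  =(1+o(1))\Sing(n).
\]

For the second term, observe that a composite $x\le2N$ with $F(x)\ne0$
is a product of two primes $>Y$ or of three primes $>z$.
Hence $x=mp$, where $m\le(2N)^{2/3}$ is a prime in $(Y,\sqrt{2N}]$ or a
product of two primes in $(z,2N/z^2]$.
These $m$ satisfy $\sum1/m\ll\eta$.
On $[1,2N]$ the function $\Lambda-\cL F$ is $O(\cL)$ at such $x$, at
higher prime powers and at the primes below $\eta N$.
It is $O(\eta\cL)$ at the other primes and vanishes elsewhere.
Higher prime powers in either variable contribute $O(N^{2/3})$.
Leaving them aside, the upper bound sieve \cite[Theorem 2.2]{HRi} gives
\[
  \sum_{p\le y/m}(\Lambda+\Lambda^\sharp)(|n-mp|)
  \ll\frac{\Sing(n)\,y}{m\cL}\qquad(\eta N\le y\le2N)
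\]
for these $m$ and for $m=1$.
So the second term is $O(\eta\Sing(n)N)$, with an absolute constant.

For the third term we use
$[F,G]_n=\int_0^1\widehat F(\alpha)\widehat G(\pm\alpha)e(-n\alpha)\dx\alpha$.
Let $Q$ be a large fixed power of $\cL$, and let $\minor$ be the
complement of the arcs $|\alpha-a/q|\le Q/N$, $q\le Q$.
On these arcs $\widehat G(\pm\alpha)\ll_CN\cL^{-C}$ for every $C$, by the
Siegel--Walfisz theorem and the fundamental lemma.
Their contribution is therefore $O(N\cL^{-2})$.
In the next section we prove that
\begin{equation}\label{local}
  \int_{J\cap\minor}|\widehat F(\alpha)|^2\dx\alpha\ll\frac{N\cL^3}{Q}
  \qquad\text{for every arc $J$ of length $2/H$.}
\end{equation}
Majorize $\one_I$ by a function whose Fourier transform is $O(H)$ and is
supported in $[-1/H,1/H]$.
Since $\sum|F|^2\ll N$ and $\sum|G|^2\ll N\cL$, Cauchy's inequality and
\eqref{local} give
\[
  \sum_{n\in I}\Bigl|\int_{\minor}\widehat F(\alpha)\widehat G(\pm\alpha)
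  e(-n\alpha)\dx\alpha\Bigr|^2
  \ll H\int_{\minor}|\widehat F\widehat G|\cdot
  \sup_J\int_{J\cap\minor}|\widehat F\widehat G|
  \ll\frac{HN^2\cL^{5/2}}{Q^{1/2}}.
\]
If $Q$ is large enough, the third term of \eqref{split} is thus at most
$\eta N$ in modulus, with $O(H\cL^{-A})$ exceptions.
As $\Sing(n)\ge1$ and $\eta$ is arbitrary, Theorem~\ref{main} follows.

\section{The minor arcs}\label{sec:minor}

Here we deduce \eqref{local} from Theorem~\ref{mean} and from
Lemma~\ref{transfer} below.
Let $\omega^*(d)$ count the primes in $(z_0,z]$ that divide $d$.
Unless $p^2\mid x$ for some $p>z_0$, we have
\begin{equation}\label{ramare}
  \rho(x,z)g(x)=\rho(x,z_0)g(x)-\sum_{\substack{dp=x\\ z_0<p\le z}}a(d),
  \qquad a(d)=\frac{\rho(d,z_0)g(d)}{1+\omega^*(d)}\ll1 .
\end{equation}
For the $O(N/z_0)$ excluded $x\le3N$ the error is bounded, so it is
negligible by Parseval's identity.

\subsection{The linear sum}
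Replace $\rho(x,z_0)$ in \eqref{ramare} by the upper bound sieve weights
of level $N^{\eta/2}$ from the fundamental lemma.
The error is at most the divisor function, and its $\ell^1$ norm is
$O_C(N\cL^{-C})$ for every $C$. Hence its $\ell^2$ norm is negligible too.
We are left with $V(x/N)\sum_{l\mid x}\lambda_l$, where $|\lambda_l|\le1$
and $l\le N^{(1-\eta)/2}$. By Poisson summation its exponential sum is
\[
  N\sum_{q\le N^{(1-\eta)/2}}\Bigl(\sum_{q\mid l}\frac{\lambda_l}{l}\Bigr)
  \sum_{(a,q)=1}\int V(u)\,e\bigl(Nu(\alpha-a/q)\bigr)\dx u .
\]
The sum over $l$ is $O(\cL/q)$.
The fractions are $N^{\eta-1}$-spaced, so only the one nearest to
$\alpha$ matters.
There are $O(1+K^2/H)$ of them within $1/H$ of $J$ with $q\le2K$.
Summing over dyadic $K\ge Q$, and using the rapid decay of the integral
when $q\le Q$, we get a contribution $O(N\cL^3/Q^2)$ to \eqref{local}.

\subsection{The bilinear sums near a small denominator}
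The last sum in \eqref{ramare} splits into $O(\cL)$ pieces
\[
  F_1(x)=V(x/N)\sum_{dp=x}a(d)b(p),\qquad D<d\le2D,\quad DL\asymp N,
\]
where $z_0\le L\le z$ and $b$ is the indicator of the primes in
$(L,\min(2L,z)]$.
It suffices to prove $\int_{J\cap\minor}|\widehat F_1|^2\ll N\cL/Q$.
Let $\alpha$ be the centre of $J$, and choose a reduced fraction $a_0/q$
with $q\le H/Q$ and $|\alpha-a_0/q|\le Q/(qH)$.

Suppose that $q\le Q$.
The points of $J\cap\minor$ are then $a_0/q+\beta$ with
$Q/N\le|\beta|\le2Q/H$.
As $F_1$ is supported on integers coprime to $q$, expansion into
characters gives
\[
  |\widehat F_1(a_0/q+\beta)|^2\le
  \sum_{\chi\bmod q}|\widehat{F_1\chi}(\beta)|^2 .
\]
Since $L\ge z_0$, the Vinogradov--Korobov zero-free region and Siegel's
theorem give
\[
  \sum_pb(p)\chi(p)p^{-1-it}\ll1/Q\qquad(Q\ll|t|\le N).
\]
Apply Lemma~\ref{transfer}, and then Theorem~\ref{mean} with
$\min(\eps,\eta)/2$ in place of $\eps$.
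Each character contributes $O(N\cL/Q^2)$, which is enough.

\subsection{The remaining bilinear sums}
Now suppose that $Q<q\le H/Q$.
By Mellin inversion we may remove $V$, allowing $a$ and $b$ to be
arbitrary bounded coefficients.
Take an even $w\in C_c^\infty(\R)$ whose Fourier transform is
non-negative and at least $1$ on $[-1,1]$. Then
\begin{equation}\label{det}
  \int_J|\widehat F_1|^2\le\frac1H\sum_{(d,p),(d',p')}
  a(d)\overline{b(p)}\;\overline{a(d')}b(p')\,
  w(\Delta/H)\,e(\alpha\Delta),\qquad\Delta=dp'-d'p .
\end{equation}
There are $O(N+NH/L)$ non-zero terms with $p\mid d$ or $p'\mid d'$, and
we discard them.
Cut the range of $d/p$ into $O(N/H)$ intervals of length $H/L^2$.
The fractions are now reduced, so each interval contains $O(H)$ of them,
and it interacts with $O(1)$ intervals.

For two interacting intervals near $\theta$, all the points $(d,p)$ and
$(d',p')$ lie in a parallelogram $|v|\le2L$, $|u-\theta v|\le CH/L$, of
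area $\asymp H$. Let $\lambda_1\le\lambda_2$ be its successive minima, so
that $\lambda_1\lambda_2\asymp1/H$.

If $\lambda_1<Q/H$, there is an integer vector $(u,v)\ne0$ with
$|v|\le2LQ/H$ and $up-vd\ll Q$ for all our points.
Here $v\ne0$, because $L\ge z_0$.
For each $p$ this confines $d$ to $O(LQ^2/H)$ classes modulo $p$.
Altogether there are $O(NQ^2/H)$ such points, and they contribute
$O(NQ^2/H)$ to \eqref{det}.

If $\lambda_1\ge Q/H$, use a reduced basis of $\Z^2$.
Our points have coordinates $|l_j|\le M_j\asymp1/\lambda_j$, where
$M_1M_2\asymp H$ and $M_1,M_2\ll H/Q$, and
$\Delta=\pm(l_1l_2'-l_2l_1')$.
The factor $w(\Delta/H)$ is a smooth function of the $l_j/M_j$ and
$l_j'/M_j$, so a Fourier series separates its variables at bounded cost.
By the large sieve, the matrix $(e(\alpha l_1l_2))$ has squared norm
\[
  \ll(M_1+q)(1+M_2/q)\ll H/Q .
\]
The matrix $(e(\alpha\Delta))$ is a tensor product of two such matrices,
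so its norm is $O(H/Q)$.
The total contribution to \eqref{det} is
$\ll H^{-1}\cdot(N/H)\cdot(H/Q)\cdot H=N/Q$.
This proves \eqref{local}.

\section{Lemmas}

The rest of the paper proves Theorem~\ref{mean}, and the notation of
\S\ref{sec:settings}--\ref{sec:minor} is no longer in force.
We write $U\lesssim U'$ for $|U|\le X^{o(1)}U'$, and $\E$ for the average
over a finite set.
Implied constants may depend on all fixed parameters.
We use freely the divisor bound, the large sieve and the mean value
theorem for Dirichlet polynomials \cite[Chapters 7 and 9]{IK}.

\begin{Lemma}\label{zeta}
For every $\eps>0$ there is $\kappa\in(0,\eps)$ such that, for
$X^{\eps}\le M\le X$,
\begin{equation}\label{zetasum}
  \frac1M\sum_{M<m\le M'}m^{it}\ll\frac1{1+|t|}+X^{-\kappa}
  \qquad(M'\le2M,\ |t|\le X^3).
\end{equation}
If $|a_m|\le1$ and $\cW\subset[-X,X]$ has measure at most $X^\kappa$, then
\[
  \int_{\cW}\Bigl|\sum_{M<m\le2M}a_mm^{-1-it}\Bigr|^2\dx t\ll\log X .
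\]
\end{Lemma}

\begin{proof}
For $|t|\le M$, compare the sum in \eqref{zetasum} with an integral.
For $|t|>M$, use van der Corput's derivative tests \cite[Chapter 8]{IK};
the order needed is bounded in terms of $\eps$.
By duality and Schur's test, the last integral is
$\ll\sup_{t\in\cW}\int_{\cW}|\sum_mm^{-1+i(t-t')}|\dx t'$,
and \eqref{zetasum} applies.
\end{proof}

\begin{Lemma}\label{transfer}
Fix $V\in C_c^\infty(0,\infty)$. For a finitely supported sequence $c_x$ put
$S(\beta)=\sum c_xV(x/X)e(\beta x)$ and $\cD(t)=\sum c_xx^{-1-it}$.
There is $C=C(V)$ such that, for $1\le T_0\le T_1$,
\[
  \int_{T_0\le X|\beta|\le T_1}|S(\beta)|^2\dx\beta\ll
  X\int_{T_0/C\le|t|\le CT_1}|\cD(t)|^2\dx t+\frac{X}{T_0^3}\sup_t|\cD(t)|^2 .
\]
\end{Lemma}

\begin{proof}
By Mellin inversion,
\[
  S(\beta)=\frac1{2\pi}\int_\R\cD(t)\int V(x/X)e(\beta x)x^{it}\dx x\dx t .
\]
Unless $X|\beta|/C\le|t|\le CX|\beta|$, integration by parts bounds the
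inner integral by $O(X(|t|+X|\beta|)^{-3})$.
So we may restrict $t$ to the stated range, at the cost of the last term.
Now apply Plancherel's theorem in $\beta$, and again in $\log x$.
\end{proof}

\section{Passing to fractions}\label{sec:fractions}

Let $X=DL$, let $\cP$ be the set of primes in $(L,2L]$, and put
\[
  \cI=\{(d,p): D<d\le2D,\ p\in\cP,\ p\nmid d\}.
\]
The fractions $d/p$ with $(d,p)\in\cI$ are distinct and
$(2L)^{-2}$-spaced. Given a positive integer $H$, a \emph{cell} is an
interval $[jH/L^2,(j+1)H/L^2)$ with $j\in\Z$.
Each cell contains $O(H)$ of these fractions.
In both propositions below, $0<\eps<1/20$ and $\delta>0$ depends only on
$\eps$.

\begin{Proposition}\label{smooth}
Let $X^{\eps}\le L\le X^{1/3-\eps}$ and $|b(p)|\le1$.
Let $c$ be a $C^1$ function supported in $[D/(4L),4D/L]$, put
$\widetilde c(t)=\int c(\theta)\theta^{-1-it}\dx\theta$, and suppose that
\[
  |c(\theta)|\le1,\qquad|\theta c'(\theta)|\le X^{1-\eps},\qquad
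  |\widetilde c(t)|\le X^{-\eps}
\]
for all $\theta$ and $t$. Then
\[
  G(d)=\frac1L\sum_{p\in\cP,\ p\nmid d}b(p)c(d/p)
  \qquad\text{satisfies}\qquad
  \sum_{d\ge1}|G(d)|^2\ll DX^{-\delta}.
\]
\end{Proposition}

\begin{Proposition}\label{colour}
Let $X^{\eps}\le H\le L\le X^{1/3-\eps}$.
Colour the cells and the integers in $(D,2D]$ so that no colour is given
to more than $DX^{-\eps}$ integers.
Call $(d,p)\in\cI$ a \emph{match} if $d$ has the colour of the cell
containing $d/p$. Then there are $O(X^{1-\delta})$ matches.
\end{Proposition}

We now deduce Theorem~\ref{mean} from Proposition~\ref{smooth}.
Put $T=X^{1-\eps}$.
If $L\le X^{\eps}$ then $\int_{-T}^T|A|^2\ll1$, and we are done.
Otherwise take $\kappa$ from Lemma~\ref{zeta} and let
\[
  \cW=\{|t|\le2T:|B(t)|>X^{-\kappa/3}\}.
\]
By that lemma $\cW$ has no subset of measure $X^{\kappa}$.
The lemma therefore applies to $\cW$ itself, and
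$\int_\cW(|A|^2+|B|^2)\ll\log X$.
This accounts for $\cS\cap\cW$.

For the complement of $\cW$ we use $|AB|=|A\overline B|$. Let
\[
  \cD(t)=\sum_{(d,p)\in\cI}\frac{a(d)\overline{b(p)}}{dp}
  \Bigl(\frac dp\Bigr)^{-it}.
\]
The difference $A\overline B-\cD$ has the form
$\sum_{u\asymp D/L}O(1/L)\,u^{-1-it}$.
It is $O(1/L)$, and its square has integral $O(X^{-\eps})$ over
$[-2T,2T]$.
Take a smooth $\psi$ with $\one_{[-1,1]}\le\psi\le\one_{[-2,2]}$ and put
\[
  c_0(\theta)=\int_{\R\setminus\cW}\psi(t/T)\cD(t)\theta^{it}\dx t .
\]
By the spacing of the fractions, the same integral over $\R$ is
\[
  \ll\frac TX\sum_{(d,p)\in\cI}\bigl(1+T|\log(\theta p/d)|\bigr)^{-2}\ll1,
\]
while the integral over $\cW$ is $O(\log X)$.
So $c_0\ll\log X$, and in the same way $\theta c_0'\ll T\log X$.

Multiply $c_0$ by a smooth cutoff equal to $1$ on $[D/(2L),2D/L]$, and
divide by a large multiple of $\log X$.
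The resulting function $c$ satisfies the hypotheses of
Proposition~\ref{smooth} with $\kappa/4$ in place of $\eps$, because
$\cD(t)\ll X^{-\kappa/3}$ on $[-2T,2T]\setminus\cW$.
Apply the proposition with coefficients $Lb(p)/p$.
By Cauchy's inequality,
\[
  \int_{\R\setminus\cW}\psi(t/T)|\cD(t)|^2\dx t
  =\sum_{(d,p)\in\cI}\frac{\overline{a(d)}b(p)}{dp}\,c_0(d/p)
  \ll X^{-\delta/2}\log X ,
\]
and Theorem~\ref{mean} follows.

\section{Multiples of small primes}\label{sec:multiples}

We keep the hypotheses of Proposition~\ref{smooth} here and in the next
section. Fix an even integer $m\ge2/\eps$, put
\[
  H=\lceil X^{\eps/2}\rceil,\qquad R=X^{\eps/(4m)},
\]
and let $\cR$ be the set of primes in $(R,2R]$. The function
\[
  \phi(d)=\sum_{r\in\cR}\Bigl(\one_{r\mid d}-\frac1r\Bigr)
\]
is $O(1)$ for $1\le d\le X$.

\begin{Lemma}\label{twist}
We have $\sum_d\phi(d)|G(d)|^2\ll DR^{-1/(2m)}$.
\end{Lemma}

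\begin{proof}
For $y\ge0$ define a graph on $\cP$ by joining $p\ne p'$ when
\[
  |ypp'-d|\le H/L\qquad\text{for an integer $d$ coprime to $pp'$.}
\]
Let $M_y$ be the symmetric matrix with entry $\phi(d)$ on such an edge
and $0$ elsewhere.
For given $p$, the reduced fraction $d/p'$ lies within $H/L^2$ of $yp$.
So all degrees are $O(H)$.

On an edge we have $c(d/p)=c(yp')+O(X^{-\eps/2})$.
Expand $|G(d)|^2$, discard the terms $p=p'$, and average each remaining
term over the interval of $y$ that corresponds to it.
With $\alpha_y(p)=(p/L)b(p)\overline{c(yp)}$ and
$J=\lceil4D/L^2\rceil$, this gives
\begin{equation}\label{fibres}
  \sum_d\phi(d)|G(d)|^2
  =\frac L{2H}\int_0^J\langle M_y\alpha_y,\alpha_y\rangle\dx y
  +O(DX^{-\eps/2}).
\end{equation}

Write $y=y_0+j$ with $y_0\in[0,1)$ fixed and $0\le j<J$.
The graph does not depend on $j$, and the integer attached to the edge
$e=\{p,p'\}$ is $d_e(j)=d_e(0)+jm_e$, where $m_e=pp'$.
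We claim that if $e_1$ differs from each of $e_2,\dots,e_{2m}$, then
\begin{equation}\label{single}
  \E_j\prod_{i=1}^{2m}\phi(d_{e_i}(j))\ll1/R .
\end{equation}
Expand the product as a sum over $r_1,\dots,r_{2m}\in\cR$.
Each term has period $O(R^{2m})$ in $j$.
Since $J\ge X^{3\eps}$, we may average over complete periods, with total
error $O(R^{4m}/J)=O(1/R)$.
The complete average factors over the distinct primes $r$ among the
$r_i$.
Each factor is $O(1/r)$, and it vanishes if $r$ occurs only once.

If $r=r_1$ occurs more than once, its factor is $O(1/r^2)$ unless
$d_{e_1}(j)$ shares its root modulo $r$ with some $d_{e_i}(j)$, $i\ge2$.
In that case $r$ divides $d_{e_1}(0)m_{e_i}-d_{e_i}(0)m_{e_1}$.
This integer is $O(L^4)$. It is non-zero, because the fractions
$d_e(0)/m_e$ are reduced and have different denominators.
So there are $O(1)$ such $r$.
As $\sum_{r\in\cR}1/r\ll1$, we obtain \eqref{single}.

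Now $|M_y^m(p,p')|^2$ is a sum over pairs of walks of length $m$ from
$p$ to $p'$. Let $W(p,p')$ be the number of these walks, and let
$W_0(p,p')$ be the number of pairs in which no edge occurs exactly once.
Such a pair uses at most $m$ distinct edges.
Hence $\sum W\ll LH^m$ and $\sum W_0\ll LH^m$.
By \eqref{single}, $\E_j|M_y^m(p,p')|^2\ll W_0+W^2/R$.
Since $H^m\ge L^2$,
\[
  \E_j\sum_{p,p'}|M_y^m(p,p')|\ll L(LH^m)^{1/2}+LH^mR^{-1/2}
  \ll LH^mR^{-1/2}.
\]
By the spectral theorem and H\"older's inequality,
\[
  |\langle M_y\alpha_y,\alpha_y\rangle|^m
  \le\|\alpha_y\|^{2m-2}\langle M_y^m\alpha_y,\alpha_y\rangle
  \ll L^{m-1}\sum_{p,p'}|M_y^m(p,p')| .
\]
Thus $\E_j|\langle M_y\alpha_y,\alpha_y\rangle|\ll LHR^{-1/(2m)}$.
Inserting this in \eqref{fibres} proves the lemma.
\end{proof}

\section{Construction of a colouring}\label{sec:colouring}

We deduce Proposition~\ref{smooth} from Proposition~\ref{colour}.
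Suppose that $\sum|G(d)|^2\gtrsim D$ along a sequence with $X\to\infty$.
Lemma~\ref{twist} gives $\sum_{r\in\cR}\sum_d|G(rd)|^2\gtrsim D$.
So there is $D_1\asymp D/R$ with
\begin{equation}\label{many}
  \E_{D_1<d\le2D_1}\E_{r\in\cR}|G(rd)|^2\gtrsim1 .
\end{equation}
Consider the $T_1\asymp D_1L/H$ cells that meet $[D_1/(2L),2D_1/L]$.
Give this set, the integers in $(D_1,2D_1]$, and $\cR$ their uniform
probability measures. For a function $f$ on the cells put
\[
  (\cA f)(d)=\frac1L\sum_{p\in\cP,\ p\nmid d}b(p)\,f(\text{cell of }d/p),
\]
and define $\cA_+$ in the same way with $b=1$.
Both operators have norm $O(1)$ on $L^1$ and on $L^\infty$, hence on
$L^2$.

Let $C(\theta)=(c(r\theta))_{r\in\cR}$, a vector in $L^2(\cR)$ of norm at
most $1$. It varies by $O(RX^{-\eps/2})$ on a cell.
We regard it as a function on cells by taking its value at the left
endpoint. Then \eqref{many} says that $\|\cA C\|_2\gtrsim1$.

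\subsection{Near orthogonality}
Put $\Gamma(\theta,\theta')=\langle C(\theta),C(\theta')\rangle$.
By Plancherel's theorem, and by extending the sums over $r,r'$ to all
integers in $(R,2R]$,
\begin{align*}
  \iint|\Gamma(\theta,\theta')|^2\frac{\dx\theta\dx\theta'}{\theta\theta'}
  &=\E_{r,r'\in\cR}\Bigl|\frac1{2\pi}\int|\widetilde c(t)|^2
    (r/r')^{it}\dx t\Bigr|^2\\
  &\lesssim\iint|\widetilde c(t)\widetilde c(t')|^2\,
    \Bigl|\frac1R\sum_{R<r\le2R}r^{i(t-t')}\Bigr|^2\dx t\dx t' .
\end{align*}
We have $|\widetilde c|\le X^{-\eps}$, $\int|\widetilde c|^2\ll1$ and
$\int t^2|\widetilde c|^2\ll X^2$.
By \eqref{zetasum}, the last expression is bounded by a negative power
of $X$. Thus, on pairs of cells,
\begin{equation}\label{gram}
  \|\Gamma\|_2\ll X^{-\kappa}
\end{equation}
for some $\kappa=\kappa(\eps)\in(0,\eps)$.
Let $\delta_0$ be the exponent that Proposition~\ref{colour} provides
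for $\kappa/2$, and put $\lambda=X^{-\min(\kappa/8,\,\delta_0/4)}$.

\subsection{Small sets that do not expand}
Call a non-empty set $\cC$ of cells a \emph{trap} if its measure $|\cC|$
is at most $X^{-\kappa}$ and $\|\cA_+\one_\cC\|_2^2\ge\lambda|\cC|$.
Take a maximal family of disjoint traps $\cC_1,\cC_2,\dots$, and let
$\Theta$ be the set of remaining cells. Put
\[
  \cT=\one_\Theta\cA^*\cA\one_\Theta,\qquad
  \cT_+=\one_\Theta\cA_+^*\cA_+\one_\Theta .
\]
Suppose that $f\ge0$, $\|f\|_1\ll1$ and $\|f\|_\infty\ll X$.
Above a suitable multiple of $X^{\kappa}$, the dyadic level sets of
$f\one_\Theta$ have measure at most $X^{-\kappa}$, and they are not traps.
The rest of $f\one_\Theta$ has $L^2$ norm $O(X^{\kappa/2})$. Hence
\[
  \|\cT_+f\|_2\ll X^{\kappa/2}+\lambda^{1/2}(\log X)\|f\|_2 .
\]
Fix $s$ with $\lambda^s\le X^{-2}$, and iterate this $s$ times, starting
from $T_1$ times the indicator of one cell.
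We find that the kernel of $\cT_+^s$ has $L^2$ norm $O(X^{\kappa/2})$.
This kernel majorizes that of $\cT^s$, and $\cT$ is positive
semi-definite. So by \eqref{gram}
\[
  \|\cA(C\one_\Theta)\|_2^{2s}=\langle\cT C,C\rangle^s
  \le\langle\cT^sC,C\rangle\ll X^{\kappa/2}\|\Gamma\|_2\ll X^{-\kappa/2}.
\]
Since $\|\cA C\|_2\gtrsim1$, it follows that $\sum_i|\cC_i|\gtrsim1$.
As $\sum_i\cA_+\one_{\cC_i}\le1$, we obtain
\[
  \E_d\max_i(\cA_+\one_{\cC_i})(d)\ge\sum_i\|\cA_+\one_{\cC_i}\|_2^2
  \gtrsim\lambda .
\]

Give the cells of $\cC_i$ the colour $i$.
Give $d$ a colour $i$ that attains the maximum, provided that the maximum
is at least $\lambda^2$.
Give every other integer and cell a colour of its own.
Each colour is used by $O(D_1X^{-\kappa}\lambda^{-2})=O(D_1X^{-3\kappa/4})$
integers, and there are $\gtrsim\lambda D_1L$ matches.
With $X_1=D_1L$ we have $X^{1-\eps/2}\le X_1\le X$, so that
$X_1^{\kappa/2}\le H\le L\le X_1^{1/3-\kappa/2}$.
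This contradicts Proposition~\ref{colour}.

\section{Short lists of colours}\label{sec:lists}

It remains to prove Proposition~\ref{colour}.
From now on we suppose that, along a sequence with $X\to\infty$, we have
colourings as in that proposition with $\gtrsim X$ matches.

The matches form an arbitrary dense subset of $\cI$, which might avoid
the sparse configurations needed in \S\ref{sec:none}.
We replace them by a weight that cannot avoid those configurations.
For real $\Psi$ on $\cI$ write
\[
  \|\Psi\|=\frac1X\sup\Bigl|\sum_{(d,p)\in\cI}\Psi(d,p)\xi(d)\beta(p)\Bigr|,
\]
the supremum being over real $\xi,\beta$ bounded by $1$.
Functions on $\cI$ are extended by zero.

\begin{Lemma}\label{lists}
For every fixed $\gamma\in(0,\eps)$ there are $\delta>0$ and a function
$w$ on $\cI$ such that:
\begin{enumerate}
\item[(a)] $0\le w\ll1$ and $\sum w\gtrsim X$;
\item[(b)] for each cell, the $d$ for which some $d/p$ lies in the cell
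  and $w(d,p)\ge X^{-\gamma}$ have at most $X^{3\gamma}$ different colours;
\item[(c)] $|X^{-1}\sum w\Psi|^4\lesssim\|\Psi\|+X^{-\delta}$ for every
  real $\Psi$ with $|\Psi|\le1$.
\end{enumerate}
\end{Lemma}

\subsection{Definition of the weight}
Let $K=\lfloor2/\gamma\rfloor+1$.
In this section $R$ is the integer part of a fixed positive power of $X$,
and $M=R^{40}$, $P=2RM$.
The power is so small that $P^{2K+40}\le X^{\gamma/2}$.
Let $\cV$ be the set of integer pairs $v=(x_0,s)$ with $0\le x_0\le2D$ and
$1\le s\le D/R$, so that $|\cV|\asymp D^2/R$.
We view $v$ as the progression
\[
  x_i=x_0+is\qquad(1\le i\le R).
\]
Integers outside $(D,2D]$ all receive one new colour.

For $\ell=(\ell_1,\ell_2)\in\{1,\dots,M\}^2$ put $e_i=i\ell_1+\ell_2$.
Then $1\le e_i\le P<L$ and
\begin{equation}\label{linear}
  \ell_1x_i-e_is=\ell_1x_0-\ell_2s,\qquad
  e_ix_{i'}-e_{i'}x_i=(i-i')(\ell_1x_0-\ell_2s).
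\end{equation}
Let $\nu_p(v)$ be the proportion of $\ell$ for which
$p\mid\ell_1x_0-\ell_2s$. Then
\begin{equation}\label{nu}
  \E_v\sum_{p\in\cP}\nu_p(v)\ll1,\qquad
  \sum_{v:\,x_i=d}\nu_p(v)\asymp\frac D{RL}\quad(D<d\le2D).
\end{equation}
The second estimate holds because, for each $\ell$, the condition puts
$s$ in one class modulo $p$.

For a tuple $\bi=(i_1,\dots,i_t)$, let $N_v(\bi)$ be the number of
progressions in $\cV$ that have the same colours as $v$ at the positions
$i_1,\dots,i_t$. Let $\Phi_v(\bi,i)$ be the indicator of
\[
  N_v(i_1,\dots,i_t,i)\ge X^{-\gamma}N_v(i_1,\dots,i_t).
\]
Let $g$ be the indicator of the matches.
For a value $0\le t<K$ chosen below, define
\[
  w(d,p)=\frac{RL}D\,\E_{\bi,i}\sum_{v:\,x_i=d}
  \nu_p(v)\,\Phi_v(\bi,i)\prod_{u=1}^tg(x_{i_u},p)
  \qquad((d,p)\in\cI).
\]

\subsection{Proof of (a)}
The upper bound follows from \eqref{nu}.
So does $\E_v\sum_p\nu_p(v)\E_ig(x_i,p)\gtrsim1$, and H\"older's
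inequality then gives
\[
  \E_v\sum_p\nu_p(v)\,\E_{i_1,\dots,i_K}\prod_{u=1}^Kg(x_{i_u},p)\gtrsim1 .
\]
Since $1\le N_v\le X^2$, for every $v$ and $i_1,\dots,i_K$ there is
$t<K$ with $\Phi_v((i_1,\dots,i_t),i_{t+1})=1$.
Some $t$ accounts for at least $1/K$ of the last sum.
For this $t$ we have $\sum w\gtrsim(RL/D)|\cV|\asymp X$.

\subsection{Proof of (b)}
Fix a cell.
Consider a choice of $\bi,i,\ell,v$ that contributes to $w(d,p)$ for some
$d/p$ in the cell. Call $(\bi,i,\ell,j)$ its \emph{record}, where
$j=(\ell_1x_0-\ell_2s)/p$ is an integer of size $O(MD/L)$.
There are $O(P^{t+4}D/L)$ possible records. By \eqref{linear},
\[
  \frac{x_{i_u}}p=\frac{e_{i_u}}{e_i}\cdot\frac dp+\frac{(i-i_u)j}{e_i},
\]
so the record confines each $x_{i_u}/p$ to $O(P)$ cells.
Each $(x_{i_u},p)$ is a match.
The record therefore leaves $O(P^t)$ possibilities for the colours of
$x_{i_1},\dots,x_{i_t}$.
For each possibility, the condition $\Phi_v(\bi,i)=1$ leaves at most
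$X^\gamma$ colours for $x_i=d$.
So $O(P^{2t+4}X^{\gamma}D/L)$ pairs of a record and a colour can occur.

If $w(d,p)\ge X^{-\gamma}$, then for some $\bi,i,\ell$ at least
$X^{-\gamma}D/(RL)$ values of $s$ contribute.
They have different records, since $jp=\ell_1d-e_is$.
The number of colours of such $d$ is thus $O(P^{2t+5}X^{2\gamma})$,
which proves (b).

\subsection{Proof of (c)}
Up to a bounded factor, $X^{-1}\sum w\Psi$ equals
\[
  \E_{\bi}\E_v\sum_p\nu_p(v)\prod_ug(x_{i_u},p)\cdot
  \E_i\Phi_v(\bi,i)\Psi(x_i,p).
\]
The product does not depend on $i$, and $\Phi_v$ does not depend on $p$.
Cauchy's inequality in $(v,p)$ removes the product.
After expanding the square, Cauchy's inequality in $(v,i,i')$ removes
$\Phi_v$. Thus
\begin{equation}\label{box}
  \Bigl|\frac1X\sum w\Psi\Bigr|^4\ll\frac1{R^2}+
  \E_{i\ne i'}\E_v\Bigl|\sum_p\nu_p(v)\Psi(x_i,p)\Psi(x_{i'},p)\Bigr|^2 .
\end{equation}
Write $x=x_i$ and $x'=x_{i'}$.
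When $p\nmid xx'$, the second identity in \eqref{linear} gives
\[
  \nu_p(v)=\frac1{p-1}\sum_{\chi\bmod p}\lambda_\chi\,\overline\chi(x)\chi(x'),
  \qquad\lambda_\chi=\E_\ell\,\chi(e_i)\overline\chi(e_{i'}).
\]

Each pair $x\ne x'$ arises from $\lesssim R$ triples $(v,i,i')$.
So the principal characters contribute to \eqref{box}
\[
  \lesssim\frac1{D^2}\sum_{x,x'}
  \Bigl|\sum_p\frac{\Psi(x,p)\Psi(x',p)}{p-1}\Bigr|^2\ll\|\Psi\| .
\]
For the last step, expand the square as a sum over $p,p'$ and fix $x'$
and $p'$.

For the other characters fix $i\ne i'$, so that $(x,x')$ determines $v$.
Let $\lambda_p^*\le1$ be the largest $|\lambda_\chi|$ with $\chi$
non-principal modulo $p$.
Extending the sum to all $x,x'$ and expanding, we get a contribution
\[
  \ll\frac R{D^2}\sum_{p,p'}\frac{\lambda_p^*}{pp'}
  \sum_{\substack{\chi\bmod p\\ \chi'\bmod p'}}
  \Bigl|\sum_x\Psi(x,p)\Psi(x,p')\,\overline\chi\chi'(x)\Bigr|^2
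  \ll R\sum_p\frac{\lambda_p^*}p .
\]
Indeed $pp'\le D$, so by orthogonality the sum over $\chi,\chi'$ is
$O(D^2)$ if $p\ne p'$ and $O(pD^2)$ if $p=p'$.

It remains to bound $\lambda_p^*$ for most $p$.
Let $k$ be the least integer with $P^k\ge L^2$.
For any arithmetic progression $E\subset[1,P]$, the large sieve gives
\[
  \sum_{p\in\cP}\ \sum_{\chi\ne\chi_0}\Bigl|\sum_{e\in E}\chi(e)\Bigr|^{2k}
  \lesssim P^{2k}.
\]
The inner sum therefore exceeds $P^{9/10}$ for $\lesssim(PL^2)^{1/5}$
characters. There are at most $P^3$ progressions.
So, apart from $O(L^{1/2})$ primes $p$, all these sums are at most
$P^{9/10}$.
When $e_i$ is fixed, $e_{i'}=e_i+(i'-i)\ell_1$ runs over a progression.
For the remaining $p$ we thus have $\lambda_p^*\le P^{19/10}M^{-2}\ll R^{-2}$.
Hence $R\sum_p\lambda_p^*/p\ll1/R$, and Lemma~\ref{lists} is proved.

\section{Non-existence of the colouring}\label{sec:none}

Let $k$ be the least integer with $L^{2k+1}\ge X$. Then $k\ge2$ and
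\begin{equation}\label{k}
  L^{k+1}\le X^{1-3\eps}.
\end{equation}
For $k=2$ this is our hypothesis on $L$.
For $k\ge3$ it follows from $L^{2k-1}<X$, which gives $L^{k+1}<X^{4/5}$.
Put $m=\lceil1/\eps\rceil$, define $\gamma$ by
\[
  (8mk+4)\gamma=\eps/8,
\]
and take $w$ from Lemma~\ref{lists}.
We study the solutions of
\begin{equation}\label{config}
  dq-h=Up_0p_1\cdots p_k,
\end{equation}
where $D<d\le2D$, $q$ is a prime in $(2L,4L]$, $1\le h\le H$, $U\ge1$ and
$\bp=(p_0,\dots,p_k)\in\cP^{k+1}$.
Since $h\le L$, every solution has $q\nmid U$ and $(d,p_i)\in\cI$, and it
is determined by $(U,q,\bp)$.
By the divisor bound, there are $\lesssim LH$ solutions with a given $d$,
and $\lesssim H$ with a given $(d,p_i)$.

\subsection{Counting solutions}
Let $\omega(d,\bp)$ count the solutions with given $d$ and $\bp$, each
weighted by the number of divisors $r$ of $U$ in
$(X^{\eps/2},2X^{\eps/2}]$. Its expected value is
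\[
  \omega_0(d,\bp)=\sum_q\sum_r\frac{H}{rp_0\cdots p_k}.
\]

\begin{Lemma}\label{count}
There is $\delta>0$ such that, for all $\xi,\beta_0,\dots,\beta_k$
bounded by $1$,
\[
  \sum_{d,\bp}(\omega-\omega_0)(d,\bp)\,\xi(d)\prod_i\beta_i(p_i)
  \ll X^{1-\delta}H .
\]
\end{Lemma}

\begin{proof}
The sum equals $\sum_{d,q,h}\xi(d)(F(dq-h)-\rho)$, where
\[
  F(x)=\sum_{\substack{r,\bp\\ rp_0\cdots p_k\mid x}}\prod_i\beta_i(p_i),
  \qquad
  \rho=\sum_{r,\bp}\frac1r\prod_i\frac{\beta_i(p_i)}{p_i}.
\]
Take $V\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,8]$, and put
$S(\alpha)=\sum_xV(x/X)(F(x)-\rho)e(\alpha x)$.
By Cauchy's inequality, the divisor bound and Parseval's identity, the
square of our sum is
\[
  \lesssim X\int_{-1/2}^{1/2}\min(H,|\alpha|^{-1})^2|S(\alpha)|^2\dx\alpha .
\]
The range $|\alpha|\ge X^{-3\eps/4}$ contributes $\lesssim X^{2-\eps/2}H^2$.
For $|\alpha|\le X^{\eps/4-1}$, Poisson summation gives $S(\alpha)\ll1$,
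since $rp_0\cdots p_k\ll X^{1-2\eps}$ by \eqref{k}.

In the remaining range the term $\rho$ is negligible, and we use
Lemma~\ref{transfer}.
The Dirichlet polynomial is $\sum_rr^{-1-it}$ times a polynomial with
coefficients $\lesssim1$, which we may restrict to integers
$\asymp X^{1-\eps/2}$.
Here $X^{\eps/4}\ll|t|\ll X^{1-3\eps/4}$.
The first factor is bounded by a negative power of $X$, by
\eqref{zetasum}.
The square of the second has integral $\lesssim1$, by the mean value
theorem.
\end{proof}

We may replace the $\beta_i(p_i)$ in Lemma~\ref{count} by $w(d,p_i)$, one
at a time, at the cost of decreasing $\delta$.
Suppose that this has been done for all $i>j$, and put
\[
  \Psi(d,p)=\frac{\xi(d)}H\sum_{\bp:\,p_j=p}(\omega-\omega_0)(d,\bp)
  \prod_{i<j}\beta_i(p_i)\prod_{i>j}w(d,p_i)\qquad((d,p)\in\cI),
\]
with $\xi$ and the $\beta_i$ real. Then $\Psi\lesssim1$.
The terms with $p_j\mid d$ contribute only $O(XH/L)$ to the sum already
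estimated, so $\|\Psi\|$ is bounded by a negative power of $X$.
Lemma~\ref{lists}(c) now gives the next step.

In the end, by H\"older's inequality and Lemma~\ref{lists}(a),
\[
  \sum_{d,\bp}\omega(d,\bp)\prod_iw(d,p_i)
  =\sum_{q,r}\frac Hr\sum_d\Bigl(\sum_p\frac{w(d,p)}p\Bigr)^{k+1}
  +O(X^{1-\delta}H)\gtrsim XH .
\]
The terms with some $w(d,p_i)<X^{-\gamma}$ contribute
$\lesssim X^{1-\gamma}H$.
Hence $\gtrsim XH$ solutions of \eqref{config} have
$w(d,p_i)\ge X^{-\gamma}$ for every $i$.
We keep only these, and give each the colour of its $d$.

\subsection{Each pair $(U,q)$ carries few colours}
Call $(U,q)$ the \emph{base} of a solution.
We have $Uq\asymp X/L^k$, and there are $O(X/L^k)$ bases.
A \emph{face} of a solution consists of its base, an index $i$, and the
primes $p_j$ with $j\ne i$. There are $O(X)$ faces. Since
\[
  0<\frac d{p_i}-\frac Uq\prod_{j\ne i}p_j=\frac h{qp_i}<\frac H{L^2},
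\]
a face confines $d/p_i$ to two cells.
By Lemma~\ref{lists}(b), the solutions on a face have $O(X^{3\gamma})$
colours.

Put $H'=HX^{-4\gamma}$.
As long as some colour occurs on some face fewer than $H'$ times, delete
those solutions.
This removes $O(X^{1-\gamma}H)$ solutions in all, so $\gtrsim XH$
survive.

Fix a base and a colour that survives on it, and consider only the
surviving solutions with this base and colour.
Let $\cS$ be the set of their tuples $(p_1,\dots,p_k)$.
Take a point of $\cS$ and an index $i\ge1$.
We can choose $p_0$ in at least $H'$ ways.
Keeping $p_0$, we can then replace $p_i$ by some $p_i'$ in at least $H'$
ways. If $h$ and $h'$ belong to the two solutions, \eqref{config} gives
\[
  p_i'\equiv p_i\,h'/h\pmod q .
\]
Repeating this $m$ times produces at least $H'^{\,2m}$ different
sequences $h_1,h_1',\dots,h_m,h_m'$.
The final prime and $h_1,\dots,h_m$ determine $h_1'\cdots h_m'$ modulo
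$q$. As $H^m\ge X$, the divisor bound shows that each final prime comes
from $\lesssim H^{2m}/L$ sequences.

So every line in a coordinate direction that meets $\cS$ contains
$\gtrsim LX^{-8m\gamma}$ of its points.
By induction on the dimension, $|\cS|\gtrsim L^kX^{-8mk\gamma}$.
The number of surviving solutions with our base and colour is therefore
\begin{equation}\label{rich}
  \ge|\cS|H'\gtrsim L^kHX^{-\eps/8}.
\end{equation}

A base has $O(L^kH)$ solutions, since $p_1,\dots,p_k$ and $h$ determine
$p_0$. By \eqref{rich} it carries $\lesssim X^{\eps/8}$ surviving colours.
A colour has $\lesssim DX^{-\eps}\cdot LH$ solutions, so it survives on
$\lesssim X^{1-7\eps/8}L^{-k}$ bases.
Hence the number of ordered pairs of bases that share a surviving colour
is
\begin{equation}\label{share}
  \lesssim X^{2-3\eps/4}L^{-2k}.
\end{equation}

\subsection{Conclusion}
By Cauchy's inequality, the number of ordered pairs of surviving
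solutions with the same $d$ is
\begin{equation}\label{lower}
  \gtrsim(XH)^2/D=XLH^2 .
\end{equation}
We bound it from above, marking the second solution with dashes.
Put $G=\gcd(U,U')$.

Given the first solution, $q'$ and $h'$ determine the second in
$\lesssim1$ ways. So there are $\lesssim XH^2$ pairs with $q'=q$.
Also $G\mid U$ and $G\mid dq'-h'$, which leaves $\lesssim1$ choices of $G$
and $O(L(1+H/G))$ choices of $(q',h')$.
So there are $\lesssim X^{1-\eps/2}LH^2$ pairs with $G>X^{\eps/2}$.

In the other pairs $\gcd(Uq',U'q)=G\le X^{\eps/2}$, and
\[
  Uq'\,p_0\cdots p_k-U'q\,p_0'\cdots p_k'=h'q-hq' .
\]
Given the two bases, $h$ and $h'$, this puts $p_0\cdots p_k$ in one class
modulo $U'q/G$. Since $L^{2k+1}\ge X$, there are
$O(X^{\eps/2-1}L^{2k+1})$ choices for $\bp$ and $\bp'$.
The two bases share the colour of $d$.
By \eqref{share}, the number of these pairs is
\[
  \lesssim X^{2-3\eps/4}L^{-2k}\cdot H^2\cdot X^{\eps/2-1}L^{2k+1}
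  =X^{1-\eps/4}LH^2 .
\]
The three upper bounds together contradict \eqref{lower}.
This proves Proposition~\ref{colour}, and with it
Proposition~\ref{smooth} and Theorems~\ref{mean} and~\ref{main}.

\end{document}
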